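\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title{The optimal range for maximal regularity in phase problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove gradient H\"older regularity for minimizers of Orlicz multi-phase functionals $\int_\Om F(x,v,Dv)\,dx$ under weaker balance conditions than those of Baasandorj and Byun. The integrand need not be differentiable in $v$.

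For power growth the result is optimal for every choice of the parameters. All local minimizers of $\int_\Om(|Dv|^p+a(x)|Dv|^q)\,dx$ have locally H\"older continuous gradient, for all $0\le a\in C^{0,\alpha}$, if and only if
\[
q-p\le\alpha\max\Big\{1,\frac{p-1}{n-1}\Big\}\qquad\text{and}\qquad (q-p)(n-1-p)\le p(p+\alpha).
\]
The second inequality is the exact condition for local boundedness. We also settle the borderline case $q=p+\alpha/(1-\gamma)$ for minimizers in $C^{0,\gamma}$: regularity holds if and only if $\gamma\le (p-n)/(p-1)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The purpose of this paper is to determine how far apart the phases of a multi-phase functional may be if all its minimizers are to have H\"older continuous gradients. The underlying energy density is
\begin{equation}\label{psi}
\Psi(x,t):=G(t)+\sum_{i=1}^N a_i(x)H_i(t),\qquad 0\le a_i\in C^{0,\alpha_i}(\Om),\quad \alpha_i\in(0,1].
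\end{equation}
Here $\Om\subset\R^n$ is bounded and open, $n\ge2$, and $G,H_i$ belong to the class $\N$ of Definition \ref{def:N}. The basic example is Zhikov's double phase functional \cite{Zh}
\begin{equation}\label{dp}
\Pp_{p,q}(v,\Om):=\int_\Om\big(|Dv|^p+a(x)|Dv|^q\big)\,dx,\qquad 1<p\le q,\quad 0\le a\in C^{0,\alpha}(\Om).
\end{equation}
By the work of Baroni, Colombo and Mingione \cite{BCM,CM1,CM2}, a local minimizer $u$ of \eqref{dp} has locally H\"older continuous gradient in each of the cases
\begin{subequations}
\begin{align}
&q\le p+\alpha p/n,\label{k1}\\
&q\le p+\alpha\quad\text{and}\quad u\in L^\infty(\Om),\label{k2}\\
&q<p+\alpha/(1-\gamma)\quad\text{and}\quad u\in C^{0,\gamma}(\Om).\label{k3}
\end{align}
\end{subequations}
See \cite{DO} for more phases and \cite{HO1,HO2} for generalized Orlicz growth. These conditions are usually called sharp. However, the counterexamples of \cite{ELM,FMM} concern $p<n<n+\alpha<q$, and the Lavrentiev gaps of Balci, Diening and Surnachev \cite{BDS} require $q>p+\alpha\max\{1,\frac{p-1}{n-1}\}$. This leaves three questions.
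\begin{enumerate}
\item[1.] For $p>n$, H\"ast\"o and Ok \cite{HO3} recently proved the density of smooth functions for $q\le p+\alpha\frac{p-1}{n-1}$. They obtained gradient regularity for \eqref{dp} under the strict inequality. What happens at the endpoint?
\item[2.] For $p<n$, when can the boundedness assumption in \eqref{k2} be dropped? Local boundedness is known under \eqref{k1}, and under the condition $\frac1p-\frac1q\le\frac1{n-1}$ of Hirsch and Sch\"affner \cite{HS}, which makes no use of $\alpha$.
\item[3.] Is equality allowed in \eqref{k3}? This is recorded as an open problem in \cite{HO2}, where equality is treated under vanishing H\"older continuity of $u$.
\end{enumerate}

We answer all three. The positive results are proved for the functionals of Baasandorj and Byun \cite{BB},
\begin{equation}\label{F}
\F(v,\Om):=\int_\Om F(x,v,Dv)\,dx,\qquad F=F_G+\sum_{i=1}^N a_i(x)F_{H_i},
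\end{equation}
where, for some $0<\nu\le L$,
\begin{equation}\label{sa1}
\nu\Psi(x,|z|)\le F(x,y,z)\le L\Psi(x,|z|).
\end{equation}
For $\Phi\in\{G,H_1,\dots,H_N\}$, the function $F_\Phi$ is continuous, is of class $C^2$ in $z\ne0$, and satisfies
\begin{equation}\label{sa2}
\begin{cases}
|D_zF_\Phi(x,y,z)||z|+|D^2_{zz}F_\Phi(x,y,z)||z|^2\le L\Phi(|z|),\\
\nu\Phi(|z|)|z|^{-2}|\xi|^2\le D^2_{zz}F_\Phi(x,y,z)\xi\cdot\xi,\\
|D_zF_\Phi(x_1,y,z)-D_zF_\Phi(x_2,y,z)||z|\le L\omega(|x_1-x_2|)\Phi(|z|),\\
|F_\Phi(x,y_1,z)-F_\Phi(x,y_2,z)|\le L\omega(|y_1-y_2|)\Phi(|z|),
\end{cases}
\end{equation}
with $\omega(t)=\min\{t^\mu,1\}$ and $\mu\in(0,1)$. Since $F$ is only H\"older continuous in $y$, there is no Euler--Lagrange equation.

\begin{defn}
We call $u\in W^{1,1}_\loc(\Om)$ a local minimizer of $\F$ if $\Psi(\cdot,|Du|)\in L^1(\Om)$ and $\F(u,\supp(u-v))\le\F(v,\supp(u-v))$ for all $v\in W^{1,1}_\loc(\Om)$ with $\supp(u-v)\Subset\Om$.
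\end{defn}

The maximal regularity theorem of \cite[Theorem 1.1 and Remark 1.1]{BB} gives $Du\in C^{0,\theta}_\loc(\Om)$ if, for some $\lambda>0$, one of the following holds for all $i$ and all $t>0$:
\begin{subequations}
\begin{align}
&H_i(t)\le\lambda G(t)\big(1+G(t)^{\alpha_i/n}\big);\label{b1}\\
&H_i(t)\le\lambda G(t)(1+t^{\alpha_i})\quad\text{and}\quad u\in L^\infty(\Om);\label{b2}\\
&H_i(t)\le\lambda G(t)\big(1+t^{\frac{\alpha_i}{1-\gamma}}\big),\quad \lim_{\tau\to\infty}\tau^{-\frac{\alpha_i}{1-\gamma}}\frac{H_i(\tau)}{G(\tau)}=0\quad\text{and}\quad u\in C^{0,\gamma}(\Om).\label{b3}
\end{align}
\end{subequations}
The exponent $\theta\in(0,1)$ depends only on $n,N,\nu,L,\mu$, the $\alpha_i$ and the indices of $G$ and $H_i$.

We shall use two different conditions, again for all $i$ and all $t>0$. The first is
\begin{equation}\label{A}
H_i(t)\le\lambda G(t)\bigg(1+t+\Big(\frac{G(t)}{t}\Big)^{\frac1{n-1}}\bigg)^{\alpha_i}.
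\end{equation}
The second is that there exist $p,\chi\in(1,\infty)$ such that
\begin{equation}\label{B}
\frac{G(t)}{t^p}\ \text{is nondecreasing},\qquad \chi(n-1-p)\le n-1,\qquad H_i(t)\le\lambda\Big(G(t)+G(t)^{\chi(1+\frac{\alpha_i}{n-1})}\Big).
\end{equation}
The main results are as follows.

\begin{thm}[Maximal regularity]\label{T1}
Let $u$ be a local minimizer of $\F$ under \eqref{sa1}, \eqref{sa2} and \eqref{A}. Suppose that either \eqref{B} holds or $u\in L^\infty_\loc(\Om)$. Then $Du\in C^{0,\theta}_\loc(\Om)$, where $\theta\in(0,1)$ depends only on $n,N,\nu,L,\mu$, the $\alpha_i$ and the indices of $G$ and $H_i$.
\end{thm}

\begin{thm}[Local boundedness]\label{T2}
Under \eqref{sa1} and \eqref{B}, every local minimizer of $\F$ is locally bounded.
\end{thm}

\begin{rmk}\label{r1}
Theorem \ref{T1} contains the cases \eqref{b1} and \eqref{b2}. Indeed, $G(t)^{1/n}\le t+(G(t)/t)^{1/(n-1)}$ by Young's inequality. Hence, up to the value of $\lambda$, both \eqref{b1} and \eqref{b2} imply \eqref{A}. Also \eqref{b1} implies \eqref{B}, with $p$ equal to the exponent $p_0$ of \eqref{sc}. If $G(t)/t^{n-1}$ is nondecreasing, which is always so for $n=2$, then $\chi$ can be taken arbitrarily large and \eqref{B} follows from \eqref{A}.
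\end{rmk}

For power functions neither condition can be improved. Set
\[
\kappa(n,p,\alpha):=\begin{cases}
\min\Big\{\alpha,\dfrac{p(p+\alpha)}{n-1-p}\Big\}&\text{if }1<p<n-1,\\[2mm]
\alpha&\text{if }n-1\le p\le n,\\[1mm]
\alpha\,\dfrac{p-1}{n-1}&\text{if }p>n.
\end{cases}
\]

\begin{thm}[Optimal range]\label{T3}
Let $n\ge2$, $p>1$ and $\alpha\in(0,1]$.
\begin{enumerate}
\item[1.] If $G(t)=t^p$ and $H_i(t)=t^{q_i}$ with $0\le q_i-p\le\kappa(n,p,\alpha_i)$, then every local minimizer of $\F$ under \eqref{sa1} and \eqref{sa2} has locally H\"older continuous gradient.
\item[2.] If $q-p>\alpha\max\{1,\frac{p-1}{n-1}\}$, then for some $0\le a\in C^{0,\alpha}(B_1)$ the functional $\Pp_{p,q}$ has a H\"older continuous local minimizer that is not locally Lipschitz.
\item[3.] If $p<n-1$ and $q-p>\frac{p(p+\alpha)}{n-1-p}$, then for some $0\le a\in C^{0,\alpha}((-1,1)^n)$ the functional $\Pp_{p,q}$ has a local minimizer that is essentially unbounded near every point of a set of positive measure.
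\end{enumerate}
Thus all local minimizers of \eqref{dp} have locally H\"older continuous gradient, for all $\Om$ and $a$, if and only if $q-p\le\kappa(n,p,\alpha)$.
\end{thm}

\begin{thm}[The borderline H\"older case]\label{T4}
Let $n\ge2$, $p>1$, $\alpha\in(0,1]$, $\gamma\in(0,1)$ and $q=p+\frac{\alpha}{1-\gamma}$. All local minimizers of \eqref{dp} of class $C^{0,\gamma}$ have locally H\"older continuous gradient, for all $\Om$ and $a$, if and only if $\gamma\le\frac{p-n}{p-1}$.
\end{thm}

We have $\kappa(n,p,\alpha)>\alpha p/n$ unless $p=n$, so \eqref{k1} is optimal only for $p=n$. The boundedness assumption in \eqref{k2} is superfluous exactly when $p^2+2\alpha p\ge\alpha(n-1)$, in particular whenever $n\le4$. Otherwise unbounded minimizers occur for some $q\le p+\alpha$, although there is no Lavrentiev gap in that range \cite{BGS}. Theorem \ref{T4} shows that the vanishing condition in \eqref{b3} cannot be omitted in general. We claim necessity of \eqref{A} and \eqref{B} only for power functions.

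The proof of Theorem \ref{T1} starts from the fact that the energy of $u$ in a strip $\{t<u<t+h\}$ is $O(h)$. For equations, such estimates are classical in the theory of measure data \cite{BG}. The strict bound $\frac{q-1}{p-1}<1+\frac{\alpha}{n-1}$ appears in that theory too; see \cite{SYZ} and its references. A related change of the values of $u$ underlies the $C^{0,(p-n)/(p-1)}$ estimate of \cite{HO3}. At the endpoint such a bound is not enough by itself. The decisive step is to show that the constant in $O(h)$ tends to zero on small balls. We then conclude with the harmonic type approximation of \cite{BB}, which goes back to \cite{BCM}, and with the case \eqref{b3}.

For Theorem \ref{T2} we adapt the cut-off function to good $(n-1)$-dimensional slices, an idea taken from \cite{BS,HS} (see also \cite{CS}). We combine it with a Sobolev inequality on the slices that uses the H\"older continuity of the $a_i$. The first counterexample is modelled on the homogeneous solutions of linear equations in \cite{PS}. The second uses an energy comparison in the spirit of \cite{Zh,ELM,FMM}; compare also the unbounded solutions in \cite{FSS}.

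Section \ref{s2} collects preliminaries, and Theorem \ref{T2} is proved in Section \ref{s3}. Section \ref{s4} contains the estimates in level strips. Sections \ref{s5} and \ref{s6} turn them into oscillation and decay estimates, from which Theorem \ref{T1} follows in Section \ref{s7}. The counterexamples and the proofs of Theorems \ref{T3} and \ref{T4} are in Section \ref{s8}.

\section{Notations and preliminaries}\label{s2}

\subsection{Notations}
Throughout, $m:=n-1$. Suprema, infima and oscillations are essential ones, and $(v)_E$ is the mean of $v$ over $E$. The letter $c$ denotes a constant that may change from line to line. It may depend on the structural data, on $u$ and on subdomains that have been fixed, but not on the balls or levels under consideration.

\begin{defn}\label{def:N}
The class $\N$ consists of the strictly increasing convex functions $\Phi\in C^1([0,\infty))\cap C^2((0,\infty))$ with $\Phi(0)=\Phi'(0)=0$ and $1/s\le t\Phi''(t)/\Phi'(t)\le s$ for all $t>0$ and some $s\ge1$. We call $s$ an index of $\Phi$.
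\end{defn}

Fix a common index $s$ of $G,H_1,\dots,H_N$, and put $p_0:=1+1/s\le2$ and $q_0:=1+s$. Every nontrivial combination $\Phi$ of these functions with nonnegative coefficients has index $s$. For $\sigma,t,\tau>0$ it satisfies
\begin{gather}
\min\{\sigma^{p_0},\sigma^{q_0}\}\Phi(t)\le\Phi(\sigma t)\le\max\{\sigma^{p_0},\sigma^{q_0}\}\Phi(t),\label{sc}\\
\frac{\Phi(t)}t\le\frac{\Phi(\tau)}\tau+\frac{\Phi(t)}\tau,\qquad t\le\tau+\frac{\tau\,\Phi(t)}{\Phi(\tau)}.\label{Y}
\end{gather}
To see \eqref{Y}, distinguish $t\le\tau$ from $t>\tau$ and use that $\Phi(t)/t$ increases.

For a ball $B$, we define $\Psi_B^-$ and $\Psi_B^+$ by replacing each $a_i(x)$ in \eqref{psi} with $\inf_Ba_i$ and $\sup_Ba_i$, respectively. We write $\psi(x,t):=\Psi(x,t)/t$ and $\psi_B^\pm(t):=\Psi_B^\pm(t)/t$, with the value $0$ at $t=0$.

\subsection{Known results}
Results of \cite{BB} are numbered as in its arXiv version of June 2021. Without any balance condition, a local minimizer satisfies the Caccioppoli inequality \cite[Lemma 5.1]{BB}
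\begin{equation}\label{cacc}
\int_{B_\rho}\Psi(x,|D(u-k)_\pm|)\,dx\le c\int_{B_{\rho'}}\Psi\Big(x,\frac{(u-k)_\pm}{\rho'-\rho}\Big)\,dx
\end{equation}
for $k\in\R$ and concentric balls $B_\rho\Subset B_{\rho'}\subset\Om$. For $\Phi\in\N$ of index $s$ there are $\vartheta\in(0,1)$ and $c$, depending only on $n$ and $s$, such that \cite[Lemma 4.1]{BB}
\begin{equation}\label{SP}
\fint_{B_\rho}\Phi\Big(\frac{|v-(v)_{B_\rho}|}\rho\Big)\,dx\le c\Big(\fint_{B_\rho}\Phi(|Dv|)^\vartheta\,dx\Big)^{1/\vartheta}.
\end{equation}
The next lemma is standard \cite[Lemmas 6.1 and 7.1]{Gi}.

\begin{lem}\label{it}
\begin{enumerate}
\item[1.] Let $f\ge0$ be bounded, $\vartheta\in(0,1)$, and $f(\rho)\le\vartheta f(\rho')+C(\rho'-\rho)^{-b}$ for $\rho_1\le\rho<\rho'\le\rho_2$. Then $f(\rho_1)\le c(\vartheta,b)\,C(\rho_2-\rho_1)^{-b}$.
\item[2.] Let $0\le Y_{i+1}\le Cb^iY_i^{1+\eps}$ with $b>1$ and $\eps>0$. If $Y_0\le C^{-1/\eps}b^{-1/\eps^2}$, then $Y_i\le b^{-i/\eps}Y_0$.
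\end{enumerate}
\end{lem}

The following is \cite[Lemma 6.1]{BB}, combined with Jensen's inequality and with Lieberman's Lipschitz estimate \cite{Li} for the approximating function.

\begin{lem}[Harmonic type approximation]\label{ha}
Let $\Psi_0\in\N$ have index $s$ and $\Psi_0(1)=1$. Let $A_0\in C(\R^n;\R^n)\cap C^1(\R^n\setminus\{0\};\R^n)$ satisfy
\[
|A_0(z)||z|+|DA_0(z)||z|^2\le L\Psi_0(|z|),\qquad \nu\Psi_0(|z|)|z|^{-2}|\xi|^2\le DA_0(z)\xi\cdot\xi.
\]
Suppose that $\fint_{B_{1/2}}\Psi_0(|Dv|)\,dx+\fint_{B_{1/4}}\Psi_0(|Dv|)^{1+\delta_1}\,dx\le c_0$ with $\delta_1>0$, and that for some $\eps\in(0,1)$
\[
\Big|\fint_{B_{1/4}}A_0(Dv)\cdot D\varphi\,dx\Big|\le\eps\|D\varphi\|_\infty\qquad\text{for all }\varphi\in C_0^\infty(B_{1/4}).
\]
Then there is a function $w$ with $\|Dw\|_{L^\infty(B_{1/8})}\le c_1$ and $\|v-w\|_{L^1(B_{1/4})}\le c_1\eps^{s_1}$. Here $c_1,s_1>0$ depend only on $n,s,\nu,L,c_0,\delta_1$.
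\end{lem}

\subsection{A substitute for the Euler--Lagrange equation}
For a local minimizer $u$ we put
\[
A(x):=D_zF(x,u(x),Du(x)),\qquad \beta:=\mu(p_0-1)/p_0,
\]
with $D_zF(x,y,0):=0$. By \eqref{sa1}, \eqref{sa2} and convexity in $z$,
\[
|A|\le L\psi(x,|Du|),\qquad \nu\Psi(x,|Du|)\le A\cdot Du\le L\Psi(x,|Du|).
\]
In particular $A\in L^1(\Om)$ by \eqref{Y}.

\begin{lem}\label{EL}
Assume \eqref{sa1} and \eqref{sa2}. Then
\begin{equation}\label{ycont}
|D_zF(x,y_1,z)-D_zF(x,y_2,z)|\le c|y_1-y_2|^\beta\psi(x,|z|).
\end{equation}
Moreover, if $\zeta\in W^{1,1}(\Om)\cap L^\infty(\Om)$ has compact support and $\Psi(\cdot,|D\zeta|)\in L^1(\Om)$, then
\begin{equation}\label{V}
\Big|\int_\Om A\cdot D\zeta\,dx\Big|\le c\|\zeta\|_\infty^\beta\int_{\{\zeta\ne0\}}\Psi(x,|Du|+|D\zeta|)\,dx.
\end{equation}
\end{lem}

\begin{proof}
We first check that, for $|z|\le t$, $|\xi|\le\eps t$ and $\eps\in(0,1]$,
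\begin{equation}\label{tay}
|F(x,y,z+\xi)-F(x,y,z)-D_zF(x,y,z)\cdot\xi|\le c\eps^{p_0}\Psi(x,t).
\end{equation}
If $|z|\le2|\xi|$, each of the three terms is at most $c\Psi(x,|\xi|)$. Otherwise Taylor's formula bounds the left side by $c\Psi(x,|z|)(|\xi|/|z|)^2\le c\Psi(x,|z|)(|\xi|/|z|)^{p_0}$. In both cases \eqref{sc} gives \eqref{tay}.

Use \eqref{tay} at $y_1$ and at $y_2$, with $t=|z|$, $|\xi|=\eps|z|$ and $\eps^{p_0}=\omega(|y_1-y_2|)$. Together with the last line of \eqref{sa2}, this gives \eqref{ycont}.

Next compare $u$ with $u\pm\eps\zeta$. The two integrands agree a.e.\ on $\{\zeta=0\}$, so minimality, \eqref{sa2} and \eqref{tay} yield
\[
0\le\pm\eps\int_\Om A\cdot D\zeta\,dx+c\big(\eps^{p_0}+\omega(\|\zeta\|_\infty)\big)\int_{\{\zeta\ne0\}}\Psi(x,|Du|+|D\zeta|)\,dx.
\]
The choice $\eps^{p_0}=\omega(\|\zeta\|_\infty)$ proves \eqref{V}.
\end{proof}

\section{Sobolev type inequality and local boundedness}\label{s3}

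In this section we assume \eqref{B}. Let $Q_\rho=\{|x|_\infty<\rho\}$, where after a translation $Q_{2R}\Subset\Om$ and $R\le1/4$. Constants may depend on $R$.

\begin{lem}\label{face}
There are $\eps\in(0,1/n]$ and $b\ge2$ with the following property. Let $S$ be a face of $Q_\rho$ with $R\le\rho\le2R$, and let $0\le v\in W^{1,1}(S)$. With integrals and gradients taken in $S$, set
\[
E:=\int_S\big(\Psi(x,|Dv|)+G(v)+\mathbf 1_{\{v>0\}}\big).
\]
Then $\int_S\Psi(x,v)\le c(E^{1+\eps}+E^b)$.
\end{lem}

\begin{proof}
We may assume $0<E<\infty$. Since $G(t)/t^p$ is nondecreasing, the function $w=G(v)^{1/p}$ satisfies
\[
|Dw|^p\le cG(v)(|Dv|/v)^p\le c\big(G(v)+G(|Dv|)\big)\qquad\text{on }\{v>0\}.
\]
The face $S$ is an $m$-dimensional cube and $\chi(m-p)\le m$, so $W^{1,p}(S)\subset L^{p\chi}(S)$. Hence, using H\"older's inequality for the second estimate,
\begin{equation}\label{f1}
\|G(v)\|_{L^\chi(S)}\le cE,\qquad \int_SG(v)\le cE^{2-1/\chi}.
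\end{equation}

Fix $i$, write $a,H,\alpha$ for $a_i,H_i,\alpha_i$, and put $b_i:=\chi(1+\alpha/m)>1$. Let $K\ge K_0:=1+(2R)^{-\alpha}\|a\|_\infty$. Consider the maximal dyadic subcubes $Q$ of $S$ such that $\inf_Qa\ge K\ell_Q^\alpha$, where $\ell_Q$ is the side length. They do not overlap, they cover $S\cap\{a>0\}$, and $S$ is not one of them. The parent of such a cube violates the defining inequality, so H\"older continuity gives
\[
K\ell_Q^\alpha\le a\le cK\ell_Q^\alpha\ \text{ on }Q,\qquad \ell_Q\le\min\{1,cK^{-1/\alpha}\}.
\]
By the Poincar\'e inequality for $H$ on $Q$ and convexity,
\[
\int_QaH(|v-(v)_Q|)\le c\int_QaH(\ell_Q|Dv|)\le cK^{-1/\alpha}\int_QaH(|Dv|).
\]
By \eqref{B} and Jensen's inequality,
\[
H((v)_Q)\int_Qa\le c\int_QG(v)+cK\ell_Q^{m+\alpha}\Big(\fint_QG(v)^\chi\Big)^{1+\frac\alpha m}
=c\int_QG(v)+cK\Big(\int_QG(v)^\chi\Big)^{1+\frac\alpha m}.
\]
Summing over $Q$ and using \eqref{f1}, we obtain
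\[
\int_SaH(v)\le c\big(K^{-1/\alpha}E+E^{2-1/\chi}+KE^{b_i}\big).
\]
Take $K=K_0\max\{1,E^{-(b_i-1)/2}\}$. The right side is then at most $cE^{1+\eps}$ for some $\eps>0$ if $E\le1$. It is at most $cE^b$ with $b=\max\{2,b_1,\dots,b_N\}$ if $E\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
For $k\in\R$ let $v=(u-k)_+$ and
\[
E(k,\rho):=\int_{Q_\rho}\big(\Psi(x,|Dv|)+G(v)+\mathbf 1_{\{v>0\}}\big)\,dx.
\]
The Poincar\'e inequality gives $G(|u|)\in L^1(Q_{2R})$. Hence $E(k,2R)\to0$ as $k\to\infty$.

\textbf{Step 1: Choice of the cut-off function.} Let $R\le\rho_1\le\rho<\rho'\le\rho_2\le2R$, and suppose $0<E:=E(k,\rho_2)\le1$. By Fubini's theorem there is a set $U\subset(\rho,\rho')$ with $|U|\ge(\rho'-\rho)/2$ such that, for $t\in U$, the hypotheses of Lemma \ref{face} hold on each face of $Q_t$ with energy at most $2E/(\rho'-\rho)$. Set
\[
\eta(x):=|U|^{-1}\,\big|U\cap(|x|_\infty,\infty)\big|.
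\]
Then $\eta=1$ in $Q_\rho$, $\eta=0$ outside $Q_{\rho'}$, and $|D\eta|\le2(\rho'-\rho)^{-1}\mathbf 1_U(|x|_\infty)$. Lemma \ref{face} and \eqref{sc} yield
\[
\int_\Om\Psi(x,v|D\eta|)\,dx\le c(\rho'-\rho)^{-q_0-b}E^{1+\eps}.
\]
Comparing $u$ with $u-\eta v$ and using \eqref{sa1}, we get
\[
\int_{Q_\rho}\Psi(x,|Dv|)\,dx\le c\int_{Q_{\rho'}\setminus Q_\rho}\Psi(x,|Dv|)\,dx+c(\rho'-\rho)^{-q_0-b}E^{1+\eps}.
\]
Add $c$ times the left side to both sides and apply Lemma \ref{it}. This gives
\[
\int_{Q_{\rho_1}}\Psi(x,|Dv|)\,dx\le c(\rho_2-\rho_1)^{-q_0-b}E^{1+\eps}.
\]

\textbf{Step 2: Iteration.} We have $|D(G(v))|\le c(G(v)+G(|Dv|))$. The embedding $W^{1,1}\subset L^{n/(n-1)}$ and H\"older's inequality therefore give $\int_{Q_{\rho_2}}G(v)\,dx\le cE^{1+1/n}$. For $k<k'\le k+1$,
\[
G((u-k')_+)+\mathbf 1_{\{u>k'\}}\le c(k'-k)^{-q_0}G(v).
\]
Consequently, whenever $E(k,\rho_2)\le1$,
\[
E(k',\rho_1)\le c(\rho_2-\rho_1)^{-q_0-b}(k'-k)^{-q_0}E(k,\rho_2)^{1+\eps}.
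\]
Apply Lemma \ref{it} to $Y_i=E(k_0+1-2^{-i},R+2^{-i}R)$ with $k_0$ large; inductively, all $Y_i$ stay below $1$. We conclude that $u\le k_0+1$ in $Q_R$. Only \eqref{sa1} was used, so the same argument applies to $-u$.
\end{proof}

\section{Energy estimates in level strips}\label{s4}

Let $u$ be a local minimizer under \eqref{sa1} and \eqref{sa2}. No balance condition is needed in this section. For $E\subset\Om$ and an interval $I\subset\R$, put
\[
e(E,I):=\int_{E\cap\{u\in I\}}\Psi(x,|Du|)\,dx,\qquad J_E:=\sup_{0<|I|<\infty}\frac{e(E,I)}{|I|}.
\]
Since $Du=0$ a.e.\ on each level set, the endpoints of $I$ do not matter. By subdivision, the supremum may be restricted to arbitrarily short intervals.

Let $T_{t,h}(y):=\min\{(y-t)_+/h,1\}$. For a Lipschitz function $0\le\eta\le1$ with compact support in $\Om$, define
\begin{equation}\label{d}
d_\eta(t,h):=\int_\Om A\cdot D(\eta T_{t,h}(u))\,dx=\frac1h\int_{\{t<u<t+h\}}\eta A\cdot Du\,dx+\int_\Om T_{t,h}(u)A\cdot D\eta\,dx.
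\end{equation}
This quantity vanishes when $F$ is independent of $y$. In general we apply \eqref{V} to $\zeta=h\eta T_{t,h}(u)$ and to $\zeta=h\eta(T_{t,h}-T_{t,2h})(u)$. The latter function vanishes unless $t<u<t+2h$. Thus
\begin{align}
|d_\eta(t,h)|&\le ch^{\beta-1}\int_{\{\eta>0\}}\Psi(x,|Du|+h|D\eta|)\,dx,\label{d1}\\
|d_\eta(t,h)-d_\eta(t,2h)|&\le ch^{\beta-1}\int_{\{\eta>0,\ t<u<t+2h\}}\Psi(x,|Du|+h|D\eta|)\,dx.\label{d2}
\end{align}

\begin{lem}\label{strip}
$J_{\Om_0}<\infty$ for every open set $\Om_0\Subset\Om$.
\end{lem}

\begin{proof}
For $\vartheta\in[0,1]$, consider the following assertion: for every $\Om_0\Subset\Om$ there is $c$ with $e(\Om_0,I)\le c|I|^\vartheta$ whenever $|I|\le2$. It holds for $\vartheta=0$. We show that it passes from $\vartheta$ to $\vartheta':=\min\{\vartheta+\beta/2,1\}$, so that $\vartheta=1$ is reached in finitely many steps.

Fix $\eta$ with $\eta=1$ on $\Om_0$, and let $h\le1$. If $2^ih\le1$ with $i\ge0$, then \eqref{d2} and the assertion for a neighborhood of $\supp\eta$ give
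\[
|d_\eta(t,2^ih)-d_\eta(t,2^{i+1}h)|\le c(2^ih)^{\beta+\vartheta-1}\le ch^{\vartheta'-1}(2^ih)^{\beta/2}.
\]
If $2^ih\in(1/2,1]$, then $|d_\eta(t,2^ih)|\le c$ by \eqref{d1}. Summing gives $|d_\eta(t,h)|\le ch^{\vartheta'-1}$. The last integral in \eqref{d} is bounded independently of $t$ and $h$. Hence $e(\Om_0,(t,t+h))\le ch^{\vartheta'}$. Intervals of length between $1$ and $2$ are trivial.
\end{proof}

\begin{lem}\label{dloc}
Let $B=B_r\subset\Om_0\Subset\Om$ and $0<M:=\osc_Bu<\infty$. Suppose that $\eta$ vanishes outside $B$ and $|D\eta|\le4q_0/r$. Then, for all $t\in\R$ and $0<h\le M$,
\[
|d_\eta(t,h)|+\Big|\int_BA\cdot D\eta\,dx\Big|\le cM^\beta\big(J_{\Om_0}+r^m\psi_B^+(M/r)\big).
\]
\end{lem}

\begin{proof}
Let $C:=J_{\Om_0}+r^m\psi_B^+(M/r)$. For $2^ih\le M$, \eqref{d2} gives $|d_\eta(t,2^ih)-d_\eta(t,2^{i+1}h)|\le c(2^ih)^\beta C$. For $2^ih\in(M/2,M]$, \eqref{d1} and $e(B,\R)\le J_{\Om_0}M$ give $|d_\eta(t,2^ih)|\le cM^\beta C$. Summing proves the bound for $d_\eta$. Finally, $\int_BA\cdot D\eta\,dx=d_\eta(t,M)$ when $t<\inf_Bu-M$.
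\end{proof}

\section{Basic regularity results}\label{s5}

In Sections \ref{s5}--\ref{s7} we assume \eqref{sa1}, \eqref{sa2} and \eqref{A}, and $u$ is a locally bounded local minimizer. Fix open sets $\Om_1\Subset\Om_0\Subset\Om$, and put
\[
J:=1+J_{\Om_0},\qquad M_0:=1+\osc_{\Om_0}u,\qquad r_0:=\min\{1,\dist(\Om_1,\partial\Om_0)\}.
\]
All balls $B=B_r$ lie in $\Om_0$ and have $r\le1$. For $\ell>0$ define
\[
j_B(\ell):=r^m\psi_B^-(\ell/r),\qquad\text{so that}\qquad \ell\,j_B(\ell)=r^n\Psi_B^-(\ell/r).
\]
Let $\alpha_0:=\min_i\alpha_i$ and $\Theta_B(\ell):=r+\ell+j_B(\ell)^{1/m}$. Since $\osc_Ba_i\le cr^{\alpha_i}$ and $G\le\Psi_B^-$, condition \eqref{A} gives
\begin{equation}\label{K1}
(\Psi_B^+-\Psi_B^-)(\ell/r)\le c\big(\Theta_B(\ell)^{\alpha_0}+\Theta_B(\ell)\big)\Psi_B^-(\ell/r).
\end{equation}
In particular,
\begin{equation}\label{K2}
\Psi_B^+(\ell/r)\le c\big(1+j_B(\ell)^{1/m}\big)\Psi_B^-(\ell/r)\qquad\text{for }0<\ell\le M_0.
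\end{equation}
The three lemmas below also hold with $-u$ in place of $u$, by the same proofs.

\subsection{A Caccioppoli inequality with uniform constant}
We do not yet know that $j_B$ is bounded. Interpolation with Lemma \ref{strip} removes the factor $1+j_B^{1/m}$ in \eqref{K2}.

\begin{lem}\label{DG}
Suppose that $(u-k)_+\le\ell$ in $B=B_r$, where $0<\ell\le M_0$. Let $0<\rho<\rho'\le r$ and $Y:=r^{-n}|B_{\rho'}\cap\{u>k\}|$. Then
\[
e(B_\rho,(k,\infty))\le c\Big(\frac r{\rho'-\rho}\Big)^{q_0}\,Y^{1-\frac1n}\,\ell\,j_B(\ell).
\]
\end{lem}

\begin{proof}
Write $j=j_B(\ell)$, and let $X$ be the left side. By \eqref{cacc} and \eqref{K2},
\[
X\le c\Big(\frac r{\rho'-\rho}\Big)^{q_0}Y\ell j\,(1+j^{1/m}).
\]
Since $Y\le|B_1|$, this suffices if $j\le1$. If $j>1$, then $j(1+j^{1/m})\le2j^{n/m}$. Also $X\le J\ell$ by Lemma \ref{strip}. Insert these two bounds into $X=X^{m/n}X^{1/n}$.
\end{proof}

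\begin{lem}\label{iso}
Let $B=B_r$. Let $D$ be a concentric ball of radius in $[r/2,r]$, or the annulus $B_{3r/4}\setminus\overline B_{r/2}$. For $k<l$ set
\[
S:=D\cap\{k<u<l\},\qquad y:=r^{-n}\min\big\{|D\cap\{u\le k\}|,\ |D\cap\{u\ge l\}|\big\}.
\]
If $e(D,(k,l))\le\Gamma\ell j_B(\ell)$ for some $\ell,\Gamma>0$, then for every $\sigma>0$
\[
\frac{l-k}{\ell}\,y^{1-\frac1n}\le c\Big(\sigma\frac{|S|}{r^n}+\max\{\sigma^{1-p_0},\sigma^{1-q_0}\}\,\Gamma\Big).
\]
\end{lem}

\begin{proof}
The relative isoperimetric inequality in $D$ and the coarea formula give $(l-k)r^my^{1-1/n}\le c\int_S|Du|\,dx$. Estimate $|Du|$ by the second inequality in \eqref{Y}, with $\Phi=\Psi_B^-$ and $\tau=\sigma\ell/r$. Then use \eqref{sc}.
\end{proof}

\begin{lem}\label{cm}
For each $\delta\in(0,1)$ there is $\eps_0(\delta)\in(0,\min\{1,|B_{1/2}|/2\}]$ with the following property. If $(u-k)_+\le\ell$ in $B_r$ with $0<\ell\le M_0$, and $|B_r\cap\{u>k\}|\le\eps_0(\delta)r^n$, then $u\le k+\delta\ell$ in $B_{r/2}$.
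\end{lem}

\begin{proof}
Let $k_i=k+\delta\ell(1-2^{-i})$, $\rho_i=(1+2^{-i})r/2$ and $Y_i=r^{-n}|B_{\rho_i}\cap\{u>k_i\}|$. We may assume $Y_i>0$ for all $i$. Apply Lemma \ref{iso} with $D=B_{\rho_{i+1}}$ and the levels $k_i<k_{i+1}$. Here $|S|\le Y_ir^n$, and $y\ge Y_{i+1}$ because $\eps_0\le|B_{1/2}|/2$. By Lemma \ref{DG} we may take $\Gamma=c2^{iq_0}Y_i^{1-1/n}$. The choice $\sigma=Y_i^{-1/(np_0)}\ge1$ gives
\[
\delta\,2^{-i}\,Y_{i+1}^{1-\frac1n}\le c\,2^{iq_0}\,Y_i^{1-\frac1{np_0}}.
\]
Since $p_0>1$, Lemma \ref{it} shows that $Y_i\to0$ if $\eps_0$ is small enough.
\end{proof}

\subsection{H\"older continuity}
Write $M(x_0,r):=\osc_{B_r(x_0)}u$.

\begin{lem}\label{hc}
There is $\gamma_0>0$ such that $M(x_0,r)\le cr^{\gamma_0}$ for all $x_0\in\Om_1$ and $r\le r_0$.
\end{lem}

\begin{proof}
Let $M=M(x_0,r)>0$ and $k_i=\sup_{B_r}u-2^{-i}M$. Replacing $u$ by $-u$ if necessary, we may assume that $u\le k_1$ on at least half of $B_{r/2}$. Given an integer $n_0\ge1$, choose $i\in\{1,\dots,n_0\}$ with $|B_{r/2}\cap\{k_i<u<k_{i+1}\}|\le|B_r|/n_0$.

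By Lemma \ref{DG}, Lemma \ref{iso} applies to $D=B_{r/2}$ and the levels $k_i<k_{i+1}$, with $\ell=2^{-i}M$ and $\Gamma=c$. Taking $\sigma=n_0^{1/p_0}$, we obtain
\[
\big(r^{-n}|B_{r/2}\cap\{u>k_{n_0+1}\}|\big)^{1-\frac1n}\le c\,n_0^{-1+1/p_0}.
\]
Fix $n_0$ so large that Lemma \ref{cm} applies in $B_{r/2}$ with $k=k_{n_0+1}$, $\ell=2^{-n_0-1}M$ and $\delta=1/2$. Then $M(x_0,r/4)\le(1-2^{-n_0-2})M(x_0,r)$. Iteration proves the lemma.
\end{proof}

\subsection{The oscillation bound at the critical scale}
For $x_0\in\Om_1$ and $r\le r_0$, put
\[
f(x_0,r):=r^m\psi\big(x_0,M(x_0,r)/r\big).
\]

\begin{lem}\label{rec}
We have
\begin{equation}\label{rec1}
f(x_0,r/2)\le\max\big\{\tfrac12f(x_0,r),\ cJ_{B_r(x_0)}\big\}.
\end{equation}
Moreover, with $B=B_r(x_0)$ and $M=M(x_0,r)$,
\begin{equation}\label{rec2}
j_B(M)\le f(x_0,r)\le c,\qquad \Psi_B^+(t)\le c\Psi_B^-(t)\quad\text{for }0\le t\le M/r.
\end{equation}
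\end{lem}

\begin{proof}
We may assume $M>0$. Put $j=j_B(M)$, and let $k$ be a median of $u$ in $B$. Apply Lemma \ref{iso} with $D=B$, $l=k+M/8$, $\ell=M$ and $\Gamma=J_B/j$. For $\sigma\le1$ we get
\[
\big(r^{-n}|B\cap\{u\ge k+M/8\}|\big)^{1-\frac1n}\le c\big(\sigma+\sigma^{1-q_0}J_B/j\big).
\]
Choose first $\sigma$ small and then $c_*$ large. If $j\ge c_*J_B$, Lemma \ref{cm} with $\delta=1/8$ then gives $u\le k+M/4$ in $B_{r/2}$. In the same way $u\ge k-M/4$ there. Hence $M(x_0,r/2)\le M/2$, and $f(x_0,r/2)\le2^{-m}f(x_0,r)$.

If instead $j<c_*J_B\le c_*J$, then \eqref{sc} and \eqref{K2} give
\[
f(x_0,r/2)\le cr^m\psi_B^+(M/r)\le c(1+j^{1/m})j\le cJ_B.
\]
This proves \eqref{rec1}.

Clearly $f\le c$ for $r\in[r_0/2,r_0]$. By \eqref{rec1} and $J_B\le J$, a uniform bound persists for all $r\le r_0$. The last assertion follows from \eqref{K2}, since $j_B$ is increasing.
\end{proof}

\section{Decay estimates}\label{s6}

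We now improve the bound $f\le c$ to $f\to0$. The idea is that if a thin level strip carries energy near the center of a ball, it must also carry a definite amount in each surrounding annulus.

\begin{lem}\label{ann}
For every $\eps>0$ there are $r_\eps\in(0,r_0]$ and $c_\eps>0$ with the following property. Let $x_0\in\Om_1$, $r\le r_\eps$ and $I=(t,t+h)$ with $0<h\le c_\eps M(x_0,r)$. For balls centered at $x_0$,
\[
e(B_{r/4},I)\ge\eps h\qquad\Longrightarrow\qquad e(B_r\setminus B_{r/4},I)\ge c_\eps h.
\]
\end{lem}

\begin{proof}
Write $B=B_r$, $M=M(x_0,r)$, $j=j_B(M)$ and $D=B_{3r/4}\setminus\overline B_{r/2}$. Constants denoted by $c$ are independent of $\eps$. By \eqref{rec2}, the right side in Lemma \ref{dloc} is at most $cM^\beta$. By Lemma \ref{hc}, we can make $M^\beta$ as small as we wish by decreasing $r_\eps$. We take $c_\eps\le1$.

\textbf{Step 1: Both sides of the strip occupy a fixed part of $D$.} Take $\eta=1$ in $B_{r/2}$, $\eta=0$ outside $B_{3r/4}$ and $|D\eta|\le4/r$. By \eqref{d},
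\begin{align*}
\nu\eps\le\frac1h\int_{\{u\in I\}}\eta A\cdot Du\,dx&=d_\eta(t,h)-\int_DT_{t,h}(u)A\cdot D\eta\,dx\\
&=d_\eta(t,h)-\int_BA\cdot D\eta\,dx+\int_D(1-T_{t,h}(u))A\cdot D\eta\,dx.
\end{align*}
For small $r_\eps$, Lemma \ref{dloc} therefore gives
\begin{equation}\label{a1}
\eps\le\frac cr\int_{D\cap\{u>t\}}\psi(x,|Du|)\,dx,\qquad \eps\le\frac cr\int_{D\cap\{u<t+h\}}\psi(x,|Du|)\,dx.
\end{equation}
Suppose that on a set $E\subset B$ the values of $u$ lie in an interval of length $\delta M$. By \eqref{Y} with $\tau=\sigma M/r$, Lemma \ref{strip} and \eqref{rec2},
\begin{equation}\label{a2}
\frac1r\int_E\psi(x,|Du|)\,dx\le c\max\{\sigma^{p_0-1},\sigma^{q_0-1}\}\,j\,\frac{|E|}{r^n}+\frac{J\delta}\sigma\qquad(\sigma>0).
\end{equation}
Apply this with $E=D\cap\{t<u<t+\delta M\}$ and $\sigma=\sqrt\delta$. Since $j\le c$, we can fix $\delta=\delta(\eps)\in(0,1)$ so that this set contributes at most $\eps/2$ to the first inequality in \eqref{a1}.

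Next apply \eqref{a2} to $E=D\cap\{u\ge t+\delta M\}$, with $1$ in place of $\delta$ and with $\sigma=\sigma(\eps)$ large. It follows that $j|E|/r^n$ is bounded below in terms of $\eps$. The second inequality in \eqref{a1} gives the same for $E=D\cap\{u\le t+h-\delta M\}$.

Both $j$ and $|E|/r^n$ are bounded above. So, provided $h\le\delta M$, there is $\eps_1=\eps_1(\eps)>0$ with
\begin{equation}\label{a3}
j\ge\eps_1,\qquad |D\cap\{u\ge t+\delta M\}|\ge\eps_1r^n,\qquad |D\cap\{u\le t\}|\ge\eps_1r^n.
\end{equation}

\textbf{Step 2: A Caccioppoli inequality above the level $t$.} Now take $\eta=1$ in $D$, $\eta=0$ outside $B\setminus B_{r/4}$ and $|D\eta|\le4/r$. Put $X:=e(B\setminus B_{r/4},I)/h$, and let $h\le\ell\le M$. The function $T_{t,\ell}-T_{t,h}$ vanishes outside $(t,t+\ell)$. Expanding $d_{\eta^{q_0}}(t,\ell)-d_{\eta^{q_0}}(t,h)$ by \eqref{d} and using Lemma \ref{dloc}, we obtain
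\[
\frac1\ell\int_{\{t<u<t+\ell\}}\eta^{q_0}\Psi(x,|Du|)\,dx\le cM^\beta+cX+\frac cr\int_{\{t<u<t+\ell\}}\eta^{q_0-1}\psi(x,|Du|)\,dx.
\]
Where $\eta>0$, use \eqref{Y} with $\tau=\sigma\ell/(r\eta)$ and $\sigma\ge1$. This gives
\[
\eta^{q_0-1}\psi(x,|Du|)\le\sigma^{q_0-1}\psi_B^+(\ell/r)+\frac r{\sigma\ell}\,\eta^{q_0}\Psi(x,|Du|).
\]
Fix $\sigma$ large, absorb the last term and use \eqref{rec2}. We arrive at
\begin{equation}\label{a4}
e(D,(t,t+\ell))\le c\,\ell\,\big(M^\beta+X+j_B(\ell)\big).
\end{equation}

\textbf{Step 3: Conclusion.} Let $\ell_i=2^{-i}\delta M$ for $0\le i\le n_0$, where $n_0=n_0(\eps)$ is chosen below. Set
\[
c_\eps:=\min\big\{2^{-n_0}\delta,\ (2^{-n_0}\delta)^{q_0-1}\eps_1\big\},
\]
and decrease $r_\eps$ so that $M^\beta\le c_\eps$. Then $h\le\ell_i$, and $j_B(\ell_i)\ge c_\eps$ by \eqref{a3} and \eqref{sc}.

Suppose that $X<c_\eps$. Then \eqref{a4} gives $e(D,(t,t+\ell_i))\le c\ell_ij_B(\ell_i)$ for all $i\le n_0$. Choose $i<n_0$ with $|D\cap\{t+\ell_{i+1}<u<t+\ell_i\}|\le|B|/n_0$. Apply Lemma \ref{iso} to these two levels, with $\ell=\ell_i$, $\Gamma=c$ and $\sigma=n_0^{1/p_0}$. By \eqref{a3} we have $y\ge\eps_1$, so
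\[
\eps_1^{1-1/n}\le c\,n_0^{-1+1/p_0}.
\]
Here $c$ and $\eps_1$ are independent of $n_0$. For $n_0$ large this is a contradiction, so $X\ge c_\eps$.
\end{proof}

\begin{lem}\label{van}
As $r\to0$, both $J_{B_r(x_0)}$ and $f(x_0,r)$ tend to zero, uniformly for $x_0\in\Om_1$.
\end{lem}

\begin{proof}
Given $\eps>0$, take an integer $n_1>J/c_\eps$ and put $\rho=4^{-n_1}r_\eps$. Suppose that $J_{B_\rho(x_0)}>\eps$. Then $M(x_0,\rho)>0$, and there is an interval $I$ with $|I|\le c_\eps M(x_0,\rho)$ and $e(B_\rho,I)>\eps|I|$. Lemma \ref{ann} applies to this $I$ with $r=4^{-i}r_\eps$ for each $0\le i<n_1$. The annuli are disjoint, so $e(B_{r_\eps},I)\ge n_1c_\eps|I|>J|I|$. This contradicts the definition of $J$.

Thus $J_{B_r(x_0)}\le\eps$ for all $r\le\rho$. The assertion on $f$ follows from \eqref{rec1} and \eqref{rec2}.
\end{proof}

\section{Proof of Theorem \ref{T1}}\label{s7}

By Theorem \ref{T2}, $u$ is locally bounded in either case, so Sections \ref{s5} and \ref{s6} apply. We work with the continuous representative of $u$.

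\textbf{Step 1: Higher integrability.} Let $B_\rho\subset\Om_1$ with $\rho\le r_0$. Combine \eqref{cacc} for $k=(u)_{B_\rho}$, then \eqref{rec2}, and then \eqref{SP} for $\Psi^-_{B_\rho}$. This gives
\[
\fint_{B_{\rho/2}}\Psi(x,|Du|)\,dx\le c\fint_{B_\rho}\Psi_{B_\rho}^-\Big(\frac{|u-(u)_{B_\rho}|}\rho\Big)\,dx\le c\Big(\fint_{B_\rho}\Psi(x,|Du|)^\vartheta\,dx\Big)^{1/\vartheta}.
\]
Fix $\Om_2\Subset\Om_1$. Let $B=B_r(x_0)\subset\Om_1$ with $x_0\in\Om_2$ and $r\le r_0$. Write $M=M(x_0,r)$ and $t_B=M/r$; we may assume $M>0$. By Gehring's lemma \cite[Theorem 6.6]{Gi} and the first inequality above, there is $\delta_1>0$, independent of $B$, such that
\begin{equation}\label{hi}
\Big(\fint_{B_{r/4}}\Psi(x,|Du|)^{1+\delta_1}\,dx\Big)^{\frac1{1+\delta_1}}\le c\fint_{B_{r/2}}\Psi(x,|Du|)\,dx\le c\Psi_B^-(t_B).
\end{equation}

\textbf{Step 2: Freezing and scaling.} Put
\[
A_B(z):=D_zF_G(x_0,u(x_0),z)+\sum_{i=1}^N\Big(\inf_Ba_i\Big)D_zF_{H_i}(x_0,u(x_0),z),
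\]
and
\[
v(x):=\frac{u(x_0+rx)-u(x_0)}M,\qquad \Psi_0(t):=\frac{\Psi_B^-(t_Bt)}{\Psi_B^-(t_B)},\qquad A_0(z):=\frac{A_B(t_Bz)}{\psi_B^-(t_B)}.
\]
By \eqref{sa2} and \eqref{hi}, the structure and integrability hypotheses of Lemma \ref{ha} hold with constants independent of $B$. It remains to check the smallness hypothesis.

By \eqref{ycont} and \eqref{sa2}, in $B$ we have
\[
|A-A_B(Du)|\le c(M^\beta+r^\mu)\psi(x,|Du|)+L\sum_{i=1}^N\Big(a_i(x)-\inf_Ba_i\Big)\frac{H_i(|Du|)}{|Du|}.
\]
Estimate the first term by \eqref{Y} with $\tau=t_B$, and the sum by \eqref{Y} with $\tau=\sigma t_B$, $\sigma\ge1$. Using \eqref{K1}, \eqref{rec2} and \eqref{hi}, and writing $\Theta=\Theta_B(M)$, we find
\[
\fint_{B_{r/4}}|A-A_B(Du)|\,dx\le c\big(M^\beta+r^\mu+\sigma^{q_0-1}(\Theta^{\alpha_0}+\Theta)+\sigma^{-1}\big)\psi_B^-(t_B).
\]
Let $\varphi\in C_0^\infty(B_{1/4})$ with $\|D\varphi\|_\infty\le1$. Apply \eqref{V} to $\zeta(x)=M\varphi((x-x_0)/r)$, for which $|\zeta|\le M$ and $|D\zeta|\le t_B$. Together with the last display, this yields
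\[
\Big|\fint_{B_{1/4}}A_0(Dv)\cdot D\varphi\,dx\Big|\le c\big(M^\beta+r^\mu+\sigma^{q_0-1}(\Theta^{\alpha_0}+\Theta)+\sigma^{-1}\big).
\]
By Lemmas \ref{hc} and \ref{van}, $M\to0$ and $\Theta\to0$ as $r\to0$, uniformly in $x_0$. Choosing first $\sigma$ large and then $r$ small, we can make the right side as small as we wish. Lemma \ref{ha} therefore provides $w$ with $|Dw|\le c_1$ in $B_{1/8}$, such that $\|v-w\|_{L^1(B_{1/4})}\to0$ uniformly as $r\to0$.

\textbf{Step 3: H\"older continuity with every exponent.} Fix $\tau\in(0,1/8)$. For $r$ below a threshold depending on $\tau$,
\[
\big|\{x\in B_\tau:|v(x)-w(0)|>(c_1+1)\tau\}\big|\le\tau^{-1}\|v-w\|_{L^1(B_{1/4})}\le\eps_0(\tau)\tau^n.
\]
Let $k_\pm:=u(x_0)+M(w(0)\pm(c_1+1)\tau)$. The set $\{k_-\le u\le k_+\}$ meets $B$, so $(u-k_+)_+\le M$ and $(k_--u)_+\le M$ in $B$. Apply Lemma \ref{cm} to $\pm u$ in $B_{\tau r}$, with $\ell=M$ and $\delta=\tau$. We obtain
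\[
M(x_0,\tau r/2)\le2(c_1+2)\,\tau\,M(x_0,r).
\]
The constant $c_1$ is independent of $\tau$. Given $\gamma\in(0,1)$, choose $\tau$ with $2(c_1+2)\tau\le(\tau/2)^\gamma$ and iterate. This gives $M(x_0,r)\le c(\gamma)r^\gamma$ for $x_0\in\Om_2$ and small $r$. The subdomains were arbitrary, so $u\in C^{0,\gamma}_\loc(\Om)$ for every $\gamma<1$.

\textbf{Step 4: Conclusion.} By \eqref{A}, $H_i/G$ is bounded on $(0,1]$. By \eqref{sc}, $H_i(t)/G(t)\le ct^{q_0}$ for $t\ge1$. Choose $\gamma$ with $\alpha_0/(1-\gamma)>q_0$. Then \eqref{b3} holds on every ball compactly contained in $\Om$. The theorem of \cite{BB} recalled in the introduction gives $Du\in C^{0,\theta}_\loc(\Om)$, with $\theta$ as stated. \qed

\section{Counterexamples and proofs of Theorems \ref{T3} and \ref{T4}}\label{s8}

\subsection{A homogeneous minimizer}

\begin{lem}\label{ex1}
Let $p>1$, $\alpha\in(0,1]$, $\gamma\in(0,1)$ and $q=p+\frac\alpha{1-\gamma}$. Suppose that $\gamma>\frac{p-n}{p-1}$, that is,
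\[
b:=n-1-(1-\gamma)(p-1)>0.
\]
Put $b_0:=\frac{n-1}{\gamma b}-1>0$. Then, for a suitable $0\le a\in C^{0,\alpha}(B_1)$, the function
\[
u(x)=|x|^\gamma\,\frac{x_n}{\sqrt{|x|^2+b_0x_n^2}},\qquad u(0)=0,
\]
is a local minimizer of $\Pp_{p,q}$ in $B_1$. It belongs to $C^{0,\gamma}(B_1)$ and is not Lipschitz near the origin.
\end{lem}

\begin{proof}
The last assertion holds because $u$ is nonzero, homogeneous of degree $\gamma$ and smooth away from $0$.

\textbf{Step 1: A linear equation.} Let $\xi=x_n/|x|$, so that $u=|x|^\gamma U(\xi)$ with $U(\xi)=\xi(1+b_0\xi^2)^{-1/2}$. Then $U'=(1+b_0\xi^2)^{-3/2}$. Set
\[
Z(\xi):=\exp(\gamma bb_0\xi^2/2),\qquad W:=Z/U',\qquad \mathcal A:=|x|^{(\gamma-1)(p-2)}W(\xi)Du.
\]
Note that $\gamma+(\gamma-1)(p-2)+n-2=b$, $WU'=Z$ and $WU=Z\xi(1+b_0\xi^2)$. In polar coordinates, for $x\ne0$,
\begin{align*}
|x|^{n-b}\Div\mathcal A&=\gamma bWU+(1-\xi^2)(WU')'-(n-1)\xi WU'\\
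&=Z\xi\big[\gamma b(1+b_0\xi^2)+\gamma bb_0(1-\xi^2)-(n-1)\big]=0,
\end{align*}
since $\gamma b(1+b_0)=n-1$.

\textbf{Step 2: The coefficient.} We have $|Du|=|x|^{\gamma-1}P(\xi)$, where $P=(\gamma^2U^2+(1-\xi^2)U'^2)^{1/2}$ is smooth and positive on $[-1,1]$. Choose $K$ with $KW>pP^{p-2}$ on $[-1,1]$, and put
\[
a(x):=|x|^\alpha\,\frac{KW(\xi)-pP(\xi)^{p-2}}{qP(\xi)^{q-2}}.
\]
This function is homogeneous of degree $\alpha$, and smooth and positive away from $0$. Hence it lies in $C^{0,\alpha}(B_1)$. Since $\alpha=(1-\gamma)(q-p)$,
\[
p|Du|^{p-2}Du+qa|Du|^{q-2}Du=K\mathcal A.
\]
Moreover $|\mathcal A|\le c|x|^{b+1-n}$, and $|Du|^p+a|Du|^q\le c|x|^{b+\gamma-n}\in L^1(B_1)$.

\textbf{Step 3: Minimality.} Let $\zeta\in W^{1,1}(B_1)$ have compact support and finite energy. By Young's inequality, $|\mathcal A||D\zeta|\in L^1(B_1)$. Suppose first that $\zeta$ is bounded. Let $\eta_\rho$ be a smooth function with $0\le\eta_\rho\le1$, $\eta_\rho=0$ in $B_\rho$, $\eta_\rho=1$ outside $B_{2\rho}$ and $|D\eta_\rho|\le2/\rho$. By Step 1,
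\[
\Big|\int\eta_\rho\,\mathcal A\cdot D\zeta\,dx\Big|=\Big|\int\zeta\,\mathcal A\cdot D\eta_\rho\,dx\Big|\le c\|\zeta\|_\infty\rho^b\to0\qquad\text{as }\rho\to0.
\]
Thus $\int\mathcal A\cdot D\zeta\,dx=0$. Truncation and dominated convergence extend this to unbounded $\zeta$. By convexity, $\Pp_{p,q}(u+\zeta,B_1)\ge\Pp_{p,q}(u,B_1)$.
\end{proof}

\subsection{An unbounded minimizer}

\begin{lem}\label{ex2}
Let $1<p<m=n-1$, $\alpha\in(0,1]$ and $q>\frac{p(m+\alpha)}{m-p}$. Let $\Om=(-1,1)^n$, and let $\Sigma\subset(-1,1)^m$ be a nonempty compact set with empty interior. Then, for a suitable $0\le a\in C^{0,\alpha}(\Om)$, there is a local minimizer of $\Pp_{p,q}$ that is essentially unbounded near every point of $\Sigma\times(-1,1)$.
\end{lem}

\begin{proof}
Write $x=(x',x_n)$, and let $B'$ denote balls in $\R^m$. The assumption on $q$ allows us to fix $b$ with
\[
\frac{m+\alpha}q<b<\frac{m-p}p.
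\]
Take a sequence $(z_k)$ in $\Sigma$ each of whose tails is dense in $\Sigma$. Choose inductively points $y_k$ with $|y_k-z_k|<1/k$ and radii $r_k\le2^{-k}$, so that the closed balls $\overline{B'_{3r_k}(y_k)}$ are disjoint subsets of $(-1,1)^m\setminus\Sigma$. This is possible because $\Sigma$ has empty interior and the earlier balls have positive distance from it. Define
\[
a(x):=\dist\Big(x',\ \R^m\setminus\bigcup_kB'_{2r_k}(y_k)\Big)^\alpha,\qquad
u_0(x):=\sum_kr_k^{-b}\min\Big\{1,\Big(3-\frac{|x'-y_k|}{r_k}\Big)_+\Big\}.
\]
Then $a\in C^{0,\alpha}(\Om)$ and $a|Du_0|^q=0$ a.e. Since $\sum_kr_k^{m-p-bp}<\infty$, we have $u_0\in W^{1,p}(\Om)$ and $E_0:=\Pp_{p,q}(u_0,\Om)<\infty$.

By the direct method, $\Pp_{p,q}$ has a minimizer $u$ in $u_0+W_0^{1,p}(\Om)$. It is a local minimizer, and its energy is at most $E_0$. On the tube $B'_{r_k}(y_k)\times(-1,1)$ we have $a\ge r_k^\alpha$ and $u_0=r_k^{-b}$. For a.e.\ $x'$, the function $(u-u_0)(x',\cdot)$ is absolutely continuous and vanishes at $\pm1$. Hence
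\[
\fint_{B'_{r_k}(y_k)}\sup_{|x_n|<1}|u(x',x_n)-r_k^{-b}|^q\,dx'\le cr_k^{-m}\int_{B'_{r_k}(y_k)\times(-1,1)}|\partial_nu|^q\,dx\le cE_0\,r_k^{-m-\alpha}.
\]
The right side is $o(r_k^{-bq})$ as $k\to\infty$. So for large $k$ there is a set of $x'\in B'_{r_k}(y_k)$ of positive measure on which $u(x',\cdot)\ge r_k^{-b}/2$ throughout $(-1,1)$. The points $y_k$ accumulate at every point of $\Sigma$, and the lemma follows.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $G(t)=t^p$ and $H_i(t)=t^{q_i}$ with $q_i\ge p$. Condition \eqref{A} holds if $q_i-p\le\alpha_i\max\{1,\frac{p-1}{n-1}\}$. If $p\ge n-1$, then \eqref{B} holds with $\chi$ large. If $p<n-1$, take $\chi=\frac{n-1}{n-1-p}$. Then \eqref{B} holds if
\[
q_i\le\frac{p(n-1+\alpha_i)}{n-1-p}=p+\frac{p(p+\alpha_i)}{n-1-p}.
\]
So part 1 follows from Theorem \ref{T1}.

For part 2, put $\gamma=1-\alpha/(q-p)$. The hypothesis says precisely that $\gamma>0$ and $(1-\gamma)(p-1)<n-1$, so Lemma \ref{ex1} applies. Part 3 is Lemma \ref{ex2} with a set $\Sigma$ of positive measure.

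Finally, \eqref{dp} is of the form \eqref{F}. If $q-p>\kappa(n,p,\alpha)$, then the hypothesis of part 2 or of part 3 holds. This proves the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
If $\gamma\le\frac{p-n}{p-1}$, then $p>n$ and $q-p=\frac\alpha{1-\gamma}\le\alpha\frac{p-1}{n-1}$. Part 1 of Theorem \ref{T3} therefore applies. If $\gamma>\frac{p-n}{p-1}$, Lemma \ref{ex1} gives a counterexample.
\end{proof}

\end{document}
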